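# GOE statistics and the Random Wave Model on Weil–Petersson surfaces

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that the Laplace eigenvalues of a Weil–Petersson random closed hyperbolic surface of large genus, in a fixed interval above $1/4$, have GOE statistics at the scale of the mean spacing. We also show that almost all of the corresponding $L^2$-normalised eigenfunctions are locally Gaussian waves of variance one, and we find the number of their nodal domains. The proofs use localised deformations of the hyperbolic structure which nearly preserve the Weil–Petersson volume.

## 1. Introduction

### 1.1. Random waves and random matrices

Two conjectures describe the Laplacian on a typical closed surface of negative curvature. Berry's Random Wave Model (RWM) [Be] says that its eigenfunctions look locally like Gaussian waves. Bohigas, Giannoni and Schmit [BGS] predict that its eigenvalues are spaced like those of the Gaussian Orthogonal Ensemble (GOE).

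Romaniega and Sartori [RS], following Bourgain [Bo], constructed solutions of the Helmholtz equation in $\mathbb R^m$ which are nearly Gaussian when seen from a random point, and deduced the Nazarov–Sodin law for their nodal domains. Those solutions are sums of many plane waves, so a central limit theorem is available. A single eigenfunction on a hyperbolic surface has no such structure.

Here we prove both predictions for closed hyperbolic surfaces in the large genus limit, the regime studied in [ABL] and [Ru].

### 1.2. The surfaces

Let $\mathbb P_g$ be the Weil–Petersson probability measure on the moduli space $\mathcal M_g$. A surface $X\in\mathcal M_g$ has area $n=4\pi(g-1)$. Let $0=\lambda_0<\lambda_1\le\dots$ be the eigenvalues of $H=-\Delta$, and let $(u_j)$ be any measurable choice of real orthonormal eigenbasis. We fix a compact interval $I\subset(1/4,\infty)$ and write
$$\varrho(\lambda)=\frac1{4\pi}\tanh\Big(\pi\sqrt{\lambda-1/4}\Big)$$
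for the Plancherel density of the hyperbolic plane $\mathbb H$.

Fix a unit vector at $o\in\mathbb H$. For $v\in T^1X$, let $\exp_v:\mathbb H\to X$ be the oriented covering map sending it to $v$, and put $f_v=f\circ\exp_v$. Choosing $v$ uniformly makes $f_v$ a random element of $C^\infty(\mathbb H)$. We compare laws in the Prokhorov distance $d_P$. The *Gaussian wave* $F_\lambda$ is the centred Gaussian field on $\mathbb H$ whose covariance is the spherical function $\varphi_\lambda(x,y)$, normalised by $\varphi_\lambda(x,x)=1$.

### 1.3. Statement of main results

Let $\mathrm{Sine}_1$ be the bulk point process of the GOE with unit intensity. It is also the local limit of the eigenangles of the Circular Orthogonal Ensemble (COE).

**Theorem 1.1.** *For every non-negative $\psi\in C_c^\infty(\mathbb R)$, as $g\to\infty$,*
$$\frac1{|I|}\int_I\exp\Big(-\sum_j\psi\big(n\varrho(E)(\lambda_j-E)\big)\Big)dE\ \longrightarrow\ \mathbb E\exp\Big(-\sum_{x\in\mathrm{Sine}_1}\psi(x)\Big)$$
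*in $\mathbb P_g$-probability.*

Thus the spectrum of one typical surface, seen from a random energy, is close to $\mathrm{Sine}_1$.

**Theorem 1.2.** *Let $\varepsilon>0$ and $r\ge1$. With probability tending to one, all but $\varepsilon g$ of the indices $j$ with $\lambda_j\in I$ satisfy*
$$d_P\Big(\sqrt n\,(u_j,\dots,u_{j+r-1})_v,\ (F^1_{\lambda_j},\dots,F^r_{\lambda_j})\Big)<\varepsilon,$$
*where the $F^i_{\lambda_j}$ are independent Gaussian waves.*

Let $\mathcal N(u)$ be the number of nodal domains of $u$. Put $c(\lambda)=\mathbb E[1/|D|]$, where $|D|$ is the area of the nodal domain of $F_\lambda$ containing $o$.

**Theorem 1.3.** *Let $\varepsilon>0$. With probability tending to one, all but $\varepsilon g$ of the indices $j$ with $\lambda_j\in I$ satisfy*
$$\big|\mathcal N(u_j)/n-c(\lambda_j)\big|<\varepsilon.$$
*Moreover $c(\lambda)>0$, and $c(\lambda)/\lambda$ tends, as $\lambda\to\infty$, to the Nazarov–Sodin constant of the random plane wave of wave number one.*

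One ingredient is the following statement, which does not determine the variance and allows it to vanish. For a positive semidefinite matrix $\Sigma$, let $F_{\lambda,\Sigma}$ be the centred Gaussian $r$-tuple with covariance $\Sigma\,\varphi_\lambda$.

**Proposition 1.4.** *Let $r\geq1$ and $\epsilon_g\to0$, and let $\lambda$ range over a compact subset of $(1/4,\infty)$. There is $\epsilon_g'\to0$ such that the following holds with probability tending to one. If $f=(f_1,\dots,f_r)$ is real, $\|f_i\|_2^2\le n$, and each $f_i$ has spectrum in $[\lambda-\epsilon_g,\lambda+\epsilon_g]$, then $d_P(f_v,F_{\lambda,\Sigma})\le\epsilon'_g$ for some $\Sigma$.*

### 1.4. Plan of the proofs

A unit vector $v$ determines a deformation of $X$ concentrated near $v$, which we call a *kick*. Its divergence for the Weil–Petersson volume is bounded, and is small for most $v$.

*Proof of Proposition 1.4, Section 3.* A non-Gaussian invariant wave has a non-zero part which can be recovered after adding an arbitrarily strong Gaussian wave. Apply an unknown subset of $k$ kicks to $X$. The recoverable part reveals the subset, whereas the noisy wave carries far fewer than $k$ bits. This forces the bad surfaces to have exponentially small volume.

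*The local law, Sections 4 and 5.* One kick acts on the Green function by a Riccati equation. Proposition 1.4 makes the imaginary part of the Green function constant in space, and this constraint must be compatible with the Riccati equation. We deduce that the Green function is close to that of $\mathbb H$ at all scales above the mean spacing.

*Proofs of Theorems 1.1 and 1.2, Section 6.* The local law fixes the variance. At the scale of the spacing, the Green function between $N$ random points is then invariant under rotations and under kicks. These generate an action of $U(N)$, so its Cayley transform is a COE matrix. Letting $N\to\infty$ identifies the eigenvalues.

Theorem 1.3 is proved in Section 7.

### 1.5. Related work

*Eigenvalues.* Rudnick [Ru] and Rudnick–Wigman [RW] found the GOE variance for smooth linear statistics on Weil–Petersson surfaces; see [Ma] for random covers. Their windows contain a number of eigenvalues tending to infinity. To our knowledge, statistics at the scale of the spacing were not known in this model.

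*Eigenfunctions.* Quantum ergodicity in large genus is due to Le Masson and Sahlsten [LS]. Abert, Bergeron and Le Masson [ABL] formulated the RWM in this limit and proved it for random superpositions of eigenfunctions. Ingremeau [In] related local limits of eigenfunctions to nodal counts.

*Graphs.* Proposition 1.4 is the analogue of the theorem of Backhausz and Szegedy [BS] on random regular graphs, extended in [DM]. Their proof uses entropy inequalities on trees, and ours is different. Bulk universality for random regular graphs of fixed degree was recently proved by OpenAI [OA] and by He, Huang and Wang [HHW]. The idea of using Gaussian eigenvectors of variance one as the input for eigenvalue statistics appears in [HHW]. Bourgade and Huang [BH] characterise random matrix statistics by loop equations. We use none of these results.

*Other borrowed ideas.* Energy-averaged limits of Herglotz functions are studied in [AW]. The invariance of chaotic scattering matrices is classical in physics [Br]. Recovering a point process from an infinite invariant matrix is the method of [BO]. Lemma 3.1 is in the spirit of [CS], and Lemma 2.2 is related to Wolpert's computations [Wo].

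### 1.6. Notation

Constants in $\lesssim$ may depend on $I$ and on the systole bound $\delta$ below. We write $\operatorname{avg}_v$ for the average over $T^1X$, $B(R)$ for the ball about $o$, and $T^\circ$ for the trace-free part of a tensor $T$. Pairings $\langle\cdot,\cdot\rangle$ are bilinear. For $\beta>1$ put
$$\omega_{\beta,v}(x)=\sum_{\exp_v(y)=x}e^{-\beta d(o,y)}.$$
This function has bounded integral. It is bounded if the systole is bounded below.

## 2. Preliminaries

### 2.1. The hyperbolic plane

Write $\varphi=\varphi_\lambda=P(\cosh d)$, with $P$ a Legendre function; then $|\varphi|\lesssim e^{-d/2}$. In polar coordinates, every solution of $Hf=\lambda f$ on $\mathbb H$ is a series in real modes $\psi_\alpha$. The modes of *order* $l$ are multiples of
$$\sinh^lr\,P^{(l)}(\cosh r)\cos l\theta,\qquad \sinh^lr\,P^{(l)}(\cosh r)\sin l\theta.$$
We normalise them so that $\varphi=\sum\psi_\alpha\otimes\psi_\alpha$. Thus $F_\lambda$ has independent standard Gaussian coefficients.

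For $z=\lambda+i\eta$ with $0\le\eta\le1$, the resolvent kernel $G_z^{\mathbb H}$ has a logarithmic singularity. For $d\geq1$, it and its derivatives are $O(e^{-(1/2+c\eta)d})$. Also
$$G^{\mathbb H}_{\lambda+i0}=G_0+i\pi\varrho\,\varphi,\qquad G_0\text{ real}.$$
Let $G_z=(H-z)^{-1}$ on $X$. If the injectivity radius at $x$ exceeds $R$, cutting off $G_z^{\mathbb H}$ gives an approximate fundamental solution. Hence
$$\big\|G_z(x,\cdot)-G_z^{\mathbb H}(x,\cdot)1_{d(x,\cdot)\le R}\big\|_2\lesssim\eta^{-C}e^{-c\eta R}.\tag{2.1}$$

### 2.2. Regular surfaces

We use the following facts from [Mi]; see also [Mo]. We have $\mathbb P_g(\mathrm{sys}<\delta)\lesssim\delta^2$. There are $c_0>0$ and $r_g\to\infty$ such that, with probability tending to one,
$$\lambda_1\ge c_0,\qquad\operatorname{area}\{\mathrm{inj}<r_g\}\le n/r_g.\tag{2.2}$$
It suffices to work on $\{\mathrm{sys}\ge\delta\}$, with $\delta$ fixed, and let $\delta\to0$ at the end. We call $X$ *regular* if $\mathrm{sys}\geq\delta$ and (2.2) holds. By (2.1), regular surfaces satisfy the Weyl law with density $n\varrho$ on fixed intervals.

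**Lemma 2.1.** *Let $X$ be regular and let $m\in L^2(X)$ have mean $\bar m$. If $|k(y)|\le\bar k(d(o,y))$, then*
$$\operatorname{avg}_v\Big|\int_{\mathbb H}k\,(m_v-\bar m)\Big|^2\lesssim\frac{\|m\|_2^2}{n}\Big(\int_{\mathbb H}\bar k\,e^{-cd}\Big)^2.$$

*Proof.* By the spectral expansion, the covariance of $m_v$ is at most $n^{-1}\|m\|_2^2\varphi_{c_0}$ in absolute value, where we take $c_0<1/4$. The mean value property gives $\iint\bar k(x)\bar k(y)\varphi_{c_0}(x,y)=(\int\bar k\varphi_{c_0})^2$, and $\varphi_{c_0}\lesssim e^{-cd}$. ∎

### 2.3. Kicks

We use the Riemannian description of Teichmüller space [Tr]. Tangent vectors are trace-free, divergence-free symmetric tensors (TT tensors), with the $L^2$ product. A path lifts to a path of hyperbolic metrics $\mathbf g$ on a fixed surface, with TT velocity. The area form is constant along it.

Put $\mathsf A=\mathbf g^{-1}\dot{\mathbf g}$ and transport unit vectors by $\dot v=-\frac12\mathsf Av$. This transport fixes base points and is an isometry of each unit circle, so it preserves the Liouville measure.

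Let $h_v$ be the TT tensor representing the functional $e\mapsto e(v,v)$. By the mean value property, $h_v$ is the periodisation under $\exp_v$ of the tensor $h=c\operatorname{Re}(dz^2)$ in the disc model. Consequently
$$|\nabla^jh_v|\lesssim_j\omega_{2,v}.$$

Let $\mathcal P_k$ be the space of surfaces with $k$ unit vectors $v_1,\dots,v_k$. Give it the product of $\mathbb P_g$ and the normalised Liouville measures. The *kick* $\partial_i$ is the vector field $\dot{\mathbf g}=h_{v_i}$, with all $k$ vectors transported as above. It satisfies
$$\partial_iH=\langle h_{v_i},\nabla^2\,\cdot\,\rangle,\qquad\langle f,(\partial_iH)f'\rangle=-\int h_{v_i}(\nabla f,\nabla f').$$

**Lemma 2.2.** *On $\{\mathrm{sys}\ge\delta\}$, the divergence of $\partial_i$ is bounded uniformly in $g$ and $k$. It tends to zero as the injectivity radius at $v_i$ tends to infinity.*

*Proof.* Let $(e_j)$ be an orthonormal basis of TT tensors. Since transport preserves the Liouville measure, the divergence is
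$$\sum_j\frac{d}{d\tau}\,\dot{\mathbf g}(v_i,v_i)=\sum_j\mathbf g(\dot{\mathsf A}v_i,v_i),$$
where the $j$th term is computed along the Weil–Petersson geodesic with initial velocity $e_j$.

The geodesic equation says that $\dot{\mathsf A}$ is orthogonal to the TT tensors. Differentiating $\operatorname{div}\mathsf A=0$ gives $\operatorname{div}\dot{\mathsf A}=\frac14d|e_j|^2$. Since
$$\operatorname{div}(\nabla^2f)^\circ=\tfrac12\,d(\Delta-2)f,\tag{2.3}$$
we obtain $\dot{\mathsf A}=(\nabla^2f_j)^\circ$, where $(\Delta-2)f_j=\frac12|e_j|^2$. The divergence is therefore $(\nabla^2f)^\circ(v_i,v_i)$, where
$$(\Delta-2)f=\tfrac12\sum_j|e_j|^2=h_v(v,v)+h_{v'}(v',v').$$
Here $v,v'$ are any two unit vectors at the point making an angle $\pi/4$.

By the periodisation formula, the right side is bounded in $C^1$. It is locally $C^1$-close to a universal constant where the injectivity radius is large. The kernel of $(\Delta-2)^{-1}$ is integrable on $\mathbb H$, so Schauder estimates finish the proof. ∎

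**Lemma 2.3.** *Let $\psi$ be the cosine mode of order $l\ge2$, and let $h^{(l)}=\operatorname{Re}(z^{l-2}dz^2)$. The integral*
$$\int h^{(l)}(\nabla\psi,\nabla\varphi(o,\cdot))$$
*is non-zero when $l=2$. For $\lambda$ outside a countable set, it is non-zero for all $l$.*

*Proof.* Integrating by parts shows that it is a non-zero multiple of
$$\int_0^\infty\tanh^{l-2}(r/2)\cosh^{-4}(r/2)\sinh^{l+3}r\ (P^{(l)}P'')(\cosh r)\,dr.$$
This is positive for $l=2$. It is analytic in $\lambda>0$.

For $\lambda=-\nu(\nu+1)$ with $-1/2<\nu<0$, the derivative $P^{(l)}(x)$ is a non-zero multiple of ${}_2F_1(l-\nu,l+\nu+1;l+1;(1-x)/2)$. Pfaff's transformation shows that this function is positive for $x\geq1$. The integral is therefore not identically zero in $\lambda$. ∎

## 3. Gaussian behaviour, proof of Proposition 1.4

### 3.1. The recoverable part

On stationary square-integrable fields, $H$ acts as the self-adjoint generator of the heat semigroup. Let $\Pi$ be its spectral projection onto $\{\lambda\}$.

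**Lemma 3.1.** *Let $U=(U_1,\dots,U_r)$ be an invariant, ergodic random solution of $HU=\lambda U$ with finite variance, which is not centred Gaussian. Let $Y$ be an independent $r$-tuple of independent Gaussian waves. There are $b\in\mathbb R^r$ and a bounded real field $\Theta(U)$, depending continuously, locally and equivariantly on $U$, such that $V=\Pi\Theta(U)$ has the following properties:*

1. *$U_0:=V-b\cdot U$ is almost surely not identically zero.*
2. *For every $t>0$, $V+t\,b\cdot Y$ is measurable with respect to $U+tY$.*

*Proof.* We first show that a stationary field with covariance $C(x)=o(e^{-d(o,x)/2})$ is annihilated by $\Pi$. If $\nu$ is its spectral measure, then
$$\int\frac{d\nu(x)}{x-z}=\int_{\mathbb H}G_z^{\mathbb H}(o,\cdot)\,C$$
for large negative $z$. By analytic continuation the same holds for $\operatorname{Im}z>0$. Thus $\nu(\{\lambda\})\le\eta\int|G^{\mathbb H}_{\lambda+i\eta}||C|\to0$.

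Let $\ell(U)=\sum a_{ij}U_j(x_{ij})$ be a finite real combination of values. Put
$$c=\mathbb Ee^{i\ell(U)},\qquad Q=\mathbb E\,\ell(Y)^2,\qquad b_j'=ic\sum_ia_{ij}\varphi(o,x_{ij}).$$
Let $\Theta'(U)(x)$ be the average of $e^{i\ell(U\circ\gamma)}$ over the $\gamma\in\mathrm{PSL}_2(\mathbb R)$ with $\gamma o=x$. Consider
$$e^{t^2Q/2}e^{i\ell(U+tY)}-e^{i\ell(U)}-ict\,\ell(Y).$$
Its correlation with its translate by $\gamma$ is
$$p(\gamma)\big(e^{t^2q(\gamma)}-1\big)-|c|^2t^2q(\gamma),$$
where $p$ and $q$ are the correlation functions of $e^{i\ell(U)}$ and $\ell(Y)$. We have $q(\gamma)=O(e^{-d(o,\gamma o)/2})$. By the Howe–Moore theorem [HM], $p(\gamma)\to|c|^2$ as $\gamma\to\infty$. The correlation is therefore $o(e^{-d(o,\gamma o)/2})$.

Averaging over rotations and applying $\Pi$ gives
$$e^{t^2Q/2}\,\Pi\Theta'(U+tY)=\Pi\Theta'(U)+t\,b'\cdot Y.$$
The left side is measurable with respect to $U+tY$. If $\Pi\Theta'(U)\ne b'\cdot U$ for some $\ell$, take real or imaginary parts and use ergodicity.

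Otherwise, write the covariance of $U$ as $\Sigma\varphi$. Pairing with $U_k(o)$ gives $\mathbb E[U_k(o)e^{i\ell(U)}]=(\Sigma b')_k$ for every $\ell$. By invariance the corresponding identity holds at every point. Hence
$$\mathbb E[\ell(U)e^{i\ell(U)}]=i\,\mathbb E[\ell(U)^2]\,\mathbb Ee^{i\ell(U)}$$
for every $\ell$. This makes $U$ centred Gaussian, a contradiction. ∎

### 3.2. Reduction to a counting problem

Suppose Proposition 1.4 fails. Elliptic estimates make the laws of the $f_v$ tight. By compactness and pigeonholing, along a subsequence there are sets $\mathcal B_g$ of regular surfaces with $\mathbb P_g(\mathcal B_g)\ge1/g$ and the following property. Each $X\in\mathcal B_g$ carries a tuple $f$ such that, uniformly on $\mathcal B_g$,

- the spectrum of $f$ shrinks to a fixed $\lambda$;
- $f_v$ converges in law to a fixed $U$ which is not centred Gaussian.

The spectral gap inequality for $e^{-H}$ passes to the limit, so $U$ is ergodic. Take $\Theta,b,V,U_0$ from Lemma 3.1.

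A continuous compactly supported function of $H$ is a uniform limit of polynomials in $e^{-H}$, whose kernel is integrable. A diagonal argument therefore gives $f_*=\chi_g(H)\Theta(f)$, with spectrum shrinking to $\lambda$, such that
$$(f,f_*)_v\to(U,V)\ \text{in law},\qquad\|f_*\|_2^2/n\to\mathbb EV(o)^2.\tag{3.1}$$
Put $f_0=f_*-b\cdot f$. Let $f^\sharp(x)$ be the $C^2$ norm of $(f,f_0)$ on the unit ball about $x$.

Call $v$ *admissible* if the injectivity radius at $v$ is at least $r_g$ and
$$\int\omega_{5/2,v}(f^\sharp)^2\le L,\qquad\Big|\int_{B(R)}\varphi(o,\cdot)\,\langle h,\nabla^2(f_0)_v\rangle\Big|\ge\kappa.\tag{3.2}$$
We can choose $L$ and $\kappa>0$, independently of large $R$, so that 99% of the vectors are admissible for large $g$. For the first condition this is Markov's inequality.

For the second, angular orthogonality and Lemma 2.3 show that the limiting integral is $(c+o_{R\to\infty}(1))(\nabla^2U_0)^\circ(v,v)$, with $c\neq0$. This is analytic in $v$. By (2.3), it vanishes identically only if $U_0=0$. By invariance, it is therefore non-zero almost surely.

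We now choose further parameters in the order
$$\varepsilon,\quad R,\ \Lambda,\quad s,\quad t,\ \varepsilon',\quad\rho.$$
Here $R,\Lambda,t$ are large and the others are small. In the rest of this section, $o(1)$ refers to $g\to\infty$ followed by $\rho\to0$. Put $k=\rho n$, adjusting $\rho$ negligibly to make this an integer.

Let $\mathcal A\subset\mathcal P_k$ consist of the $X\in\mathcal B_g$ with $k$ admissible vectors whose base points $p_i$ are at mutual distance at least $\frac12\log(1/\rho)$. Choosing the vectors successively shows that $\mathcal A$ has measure at least $0.98^k\,\mathbb P_g(\mathcal B_g)$.

For $J\subset\{1,\dots,k\}$, let $\Phi_J$ be the time-$s$ flow of $\sum_{i\in J}\partial_i$. The separation of the points keeps $\sum_i\omega_{2,v_i}$ bounded. Thus, for small $s$, the metrics along a trajectory starting in $\mathcal A$ remain $1.01$-bi-Lipschitz, and
$$|\mathbf g_\tau-\mathbf g|_{C^j}\lesssim_js\sum_{i\in J}\omega_{1.9,v_i}\qquad(0\le\tau\le s).\tag{3.3}$$
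By Lemma 2.2, the Jacobian of $\Phi_J$ on $\mathcal A$ is at least $e^{-Csk}$.

**Lemma 3.2.** *Every point of $\mathcal P_k$ belongs to $\Phi_J(\mathcal A)$ for at most $2^{k/4}$ subsets $J$.*

Given the lemma, summing over $J$ gives
$$2^ke^{-Csk}\,0.98^k\,\mathbb P_g(\mathcal B_g)\le2^{k/4}.$$
For small $s$, this contradicts $\mathbb P_g(\mathcal B_g)\geq1/g$ and proves Proposition 1.4.

### 3.3. Proof of Lemma 3.2

Fix a point $(X',v')$ in one of the images. The surface $X'$ is regular after adjusting the constants. Each relevant $J$ gives a metric on the same underlying surface, with the same area form. Its Laplacian $H$ and its functions $f,f_*,f_0$ depend on $J$. The Laplacian $H'$ of $X'$ does not.

*Step 1: the sources.* Using the metric of $X'$, put
$$m=\rho+\sum_{i=1}^k\omega_{6/5,v_i'}.$$
Then $m\lesssim1$, $\bar m=c_1\rho$ and $\|m\|_2^2\lesssim k$. By Cauchy–Schwarz and the bi-Lipschitz bound,
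$$\Big(\sum_i\omega_{1.9,v_i}\Big)^2\lesssim m\sum_i\omega_{5/2,v_i}.$$
Hence (3.2) and (3.3) give
$$\int\frac{|(H'-H)f|^2+|(H'-H)f_0|^2}{m}\lesssim s^2k.\tag{3.4}$$
Since $m\geq\rho$ and the spectrum of $f$ shrinks to $\lambda$, it follows that
$$\|m^{-1/2}(H'-\lambda-i\rho)f\|_2^2\lesssim k.\tag{3.5}$$

*Step 2: recovering $f_0$ from noisy data.* Let $\mathcal W$ be an $r$-tuple of independent complex white noises, and set
$$y=c_2(H'-\lambda-i\rho)^{-1}m^{1/2}\mathcal W.$$
Its law does not depend on $J$. By (2.1), the covariance of each component of $\operatorname{Re}y$ at $\exp_vx,\exp_vx'$ is, up to an error tending to zero in mean,
$$c_2^2\operatorname{Re}\int_{\mathbb H}G^{\mathbb H}_{\lambda+i\rho}(x,\cdot)\,\overline{G^{\mathbb H}_{\lambda+i\rho}(x',\cdot)}\;m_v.$$
The product of the kernels is $O(e^{-d})$, apart from integrable logarithmic singularities. Lemma 2.1 replaces $m_v$ by $\bar m$ with mean square error $O(\rho)$.

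The resolvent identity then gives the limit $c_1c_2^2\pi\varrho\,\varphi(x,x')$. Choose $c_2$ so that the constant is one. By (3.3), the two metrics are close on large balls about most points. Thus, seen from a random vector of $X'$, the finite-dimensional laws of $(f,f_*,\operatorname{Re}y)$ converge to those of $(U,V,Y)$. The second moments of $f_*$ and $\operatorname{Re}y$ converge as well.

By Lemma 3.1, we can approximate $V(o)+t\,b\cdot Y(o)$ in $L^2$ by a bounded continuous function $\Psi$ of finitely many values of $U+tY$. For an $r$-tuple $z$ of functions on $X'$, define
$$\hat f(z)(x)=\operatorname{avg}_{v\in T^1_xX'}\Psi(\operatorname{Re}z_v)-b\cdot\operatorname{Re}z(x).$$
For $z=f+ty$, the difference $\hat f(z)-f_0$ is the error in approximating $f_*+t\,b\cdot\operatorname{Re}y$. Say that $J$ is *compatible* with $z$ if
$$\|\hat f(z)-f_0\|_2^2\le\varepsilon'n.$$
With a sufficiently accurate $\Psi$, each $J$ is compatible with $f+ty$ with probability at least $1/2$. The Cameron–Martin formula, Cauchy–Schwarz and (3.5) now give
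$$\mathbb P(J\text{ is compatible with }ty)\ge\tfrac14e^{-Ck/t^2}.\tag{3.6}$$

*Step 3: recovering $J$ from $f_0$.* Let $\mathsf G=(H'-\lambda-i\Lambda\rho)^{-1}$ and $\zeta=(H'-H)f_0$. Define $a=a(J)\in\mathbb R^k$ by
$$a_i=\int_{B(p_i,R)}\operatorname{Im}\mathsf G(p_i,x)\,\zeta(x)\,dx.$$
On this ball, $\operatorname{Im}\mathsf G(p_i,\cdot)=\pi\varrho\varphi+o(1)$. The other kicks contribute $o(1)$ there, and normal coordinates move by $O_R(s)$ along the flow. Consequently, on the ball,
$$H'-H=1_{i\in J}\big(s\langle h,\nabla^2\,\cdot\,\rangle+O_R(s^2)\big)+o(1).$$
For $s$ small in terms of $R$, (3.2) gives
$$|a_i|\asymp s\quad(i\in J),\qquad a_i=o(1)\quad(i\notin J),\tag{3.7}$$
with constants independent of $R$.

Define two operators with values in $\mathbb R^k$:
$$(Sf')_i=\Lambda\rho\,(\operatorname{Re}\mathsf G\,f')(p_i),\qquad(T\zeta')_i=\int_{X'\setminus B(p_i,R)}\operatorname{Im}\mathsf G(p_i,x)\,\zeta'(x)\,dx.$$
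Since $\operatorname{Im}\mathsf G\,(H'-\lambda)=\Lambda\rho\operatorname{Re}\mathsf G$, we have
$$a=Sf_0-T\zeta+o(\sqrt k).\tag{3.8}$$
The error comes from $(H-\lambda)f_0$, whose norm is $o(\sqrt n)$ for fixed $\rho$.

Regard $S$ as an operator on $L^2$, and $T$ as an operator on $L^2(m^{-1})$. Their Hilbert–Schmidt norms satisfy
$$\|S\|_{HS}^2\lesssim\Lambda\rho k,\qquad\|T\|_{HS}^2\lesssim(\Lambda^{-1}+e^{-cR})k.\tag{3.9}$$
The first bound follows from (2.1). For the second, (2.1) reduces us to summing over $i$ the integrals
$$\int_{d>R}e^{-(1+c\Lambda\rho)d}\,m_{v_i'}.$$
Each is bounded by a constant times its average over a unit ball about $p_i$, with $R-1$ in place of $R$. The mean $\bar m$ contributes $O(k/\Lambda)$ in total. Lemma 2.1 and Cauchy–Schwarz bound the remainder by $Ce^{-cR}\sqrt k\,\|m\|_2$.

Remove the $\lceil\varepsilon k\rceil$ largest singular directions of each operator. Equations (3.4), (3.8) and (3.9) give a subspace $\mathcal E\subset\mathbb R^k$ of dimension at most $3\varepsilon k$, independent of $J$, such that every $J$ compatible with $z$ satisfies
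$$\operatorname{dist}\big(a(J)-S\hat f(z),\mathcal E\big)^2\lesssim\varepsilon^{-1}\big(\Lambda\varepsilon'+s^2\Lambda^{-1}+s^2e^{-cR}\big)k+o(k).$$
Our order of choices makes this distance at most $\varepsilon s\sqrt k$.

All the vectors $a(J)$ have norm $O(s\sqrt k)$. Those compatible with $z$ are therefore covered by $(C/\varepsilon)^{3\varepsilon k}$ balls of radius $3\varepsilon s\sqrt k$. By (3.7), two subsets whose vectors lie in one ball differ in $O(\varepsilon^2k)$ elements. For small $\varepsilon$, at most $2^{k/10}$ subsets are compatible with any given $z$.

Summing (3.6) over $J$ bounds the number of relevant subsets by $4\cdot2^{k/10}e^{Ck/t^2}$. This is at most $2^{k/4}$ for large $t$. ∎

### 3.4. Operators with many eigenfunctions

**Corollary 3.3.** *The following holds uniformly on a set of regular surfaces of conditional probability tending to one. Let $Q=\sum b_j\,u_j\otimes u_j$, where*
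$$b_j\geq0,\qquad\sum b_j\lesssim n,\qquad\max b_j=o(n),$$
*and $b_j=0$ unless $|\lambda_j-\lambda|\le\epsilon_g$. There is a number $\sigma\geq0$, independent of $v$, such that the kernel of $Q$ in the chart $\exp_v$ is $\sigma^2\varphi+o(1)$ in $C^\infty_{\rm loc}$, in probability over $v$.*

*Proof.* Let $y=\sum\sqrt{b_j}\,\xi_ju_j$, with independent standard Gaussians $\xi_j$. For $\phi\in C_c^\infty(\mathbb H)$, the Gaussian Poincaré inequality gives
$$\operatorname{Var}\big(\operatorname{avg}_v\cos\langle\phi,y_v\rangle\big)\lesssim\max b_j/n\to0.$$
The expectation is $\operatorname{avg}_ve^{-q(v)/2}$, where $q(v)$ is the quadratic form of $Q$ on $\phi$ in the chart $\exp_v$.

Apply Proposition 1.4 to a typical realisation of $y$, rescaled by a constant. It gives, with one $\sigma$ for any prescribed finite family of test functions,
$$\operatorname{avg}_ve^{-q(v)/2}=e^{-\sigma^2\langle\phi,\varphi\phi\rangle/2}+o(1).$$
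Using both $\phi$ and $\sqrt2\phi$ shows that the variance of $e^{-q(v)/2}$ tends to zero. Polarisation and local elliptic estimates conclude. ∎

## 4. Integration by parts on moduli space

### 4.1. The Green matrix

Write $\partial=\partial_1$. A *tame weight* is a sequence of uniformly bounded Lipschitz functions $\upsilon\geq0$ on $\mathcal M_g$, supported in $\{\mathrm{sys}\ge\delta\}$, such that
$$\liminf\mathbb E_g\upsilon>0,\qquad\mathbb E_g\operatorname{avg}_{v_1}|\partial\upsilon|\to0.$$
A smooth cutoff of the systole between $\delta$ and $2\delta$ is tame. Indeed, its derivative is bounded by $C\int_{\{\mathrm{inj}\le2\}}\omega_{2,v_1}$, whose mean tends to zero.

From now on, $X$ has law proportional to $\upsilon\,d\mathbb P_g$. The energy $E$ is uniform in $I$, and $v_1,\dots,v_N$ are uniform in $T^1X$, all independently. The support of $\upsilon$ is compact. Lemma 2.2 and the divergence theorem give
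$$\mathbb E[\partial\Psi]=o(1)\sup|\Psi|\tag{4.1}$$
for Lipschitz functions $\Psi$ on $\mathcal P_N$, which may also depend on $E$.

Take the modes at $\lambda=E$. Choose $\phi_\alpha\in C_c^\infty(\mathbb H)$, smooth in $E$ and with the same angular dependence as $\psi_\alpha$, such that $\langle\phi_\alpha,\psi_\beta\rangle=\delta_{\alpha\beta}$. For $p=(a,\alpha)$, let $\phi_p$ be the periodisation of $\phi_\alpha$ under $\exp_{v_a}$. For $q=(b,\beta)$, define
$$K_{pq}(z)=\frac{\langle\phi_p,G_z\phi_q\rangle-\delta_{ab}\langle\phi_\alpha,G_0\phi_\beta\rangle}{\pi\varrho(E)}.$$
On disjoint copies of $\mathbb H$, at $z=E+i0$, this would be $i\,\mathrm{Id}$.

Let $\omega$ be the result of applying $(H+3/4)^{-1}$ to the sum of fixed non-negative bumps at the $N$ base points. Then $\omega\asymp\sum_a\omega_{3/2,v_a}$ and $|\nabla^j\omega|\lesssim_j\omega$. For $z=E+i\eta$, put
$$Z=1+\|\omega^{1/2}G_z\omega^{1/2}\|_{\rm op},\qquad\tau_\eta=\frac1n\sum_j\frac{\eta\,(1+\lambda_j)^{-2}}{(\lambda_j-E)^2+\eta^2}.$$

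**Lemma 4.1.** *The variables $\sup_{0<\eta\le1}Z$ and $\sup_{0<\eta\le1}\tau_\eta$ are tight. The same is true if $\omega$ is replaced by $\sum_a\omega_{5/4,v_a}$. Moreover,*
$$\mathbb E\tau_\eta\lesssim1,\qquad\mathbb E\|G_z\phi_p\|_2^2\lesssim\eta^{-1},\qquad|\partial K_{pq}|+|\partial Z|\lesssim Z^2.$$

*Proof.* Bounded geometry gives
$$\sum_j(1+\lambda_j)^{-2}\lesssim n,\qquad\operatorname{avg}_{v_a}\langle\phi_p,u_j\rangle^2\lesssim\frac{(1+\lambda_j)^{-2}}n.$$
Integration in $E$ proves the expectation bounds. The Hardy–Littlewood maximal inequality controls $\sup\tau_\eta$.

On a bounded spectral interval, the operator-valued measure $\omega^{1/2}\,d1_{H\le\lambda}\,\omega^{1/2}$ has trace $O(\int\omega)=O(1)$. The maximal Cauchy transform of a finite Hilbert-space-valued measure is of weak type $(1,1)$; see [St, Chapter II]. Apply this in the Hilbert–Schmidt class. The remaining spectrum contributes a bounded operator, so $\sup Z$ is tight. Only integrability of the weight was used.

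Caccioppoli's inequality gives $\|\omega^{1/2}\nabla G_z\omega^{1/2}\|\lesssim Z$. We also have $|h_{v_1}|\lesssim\omega$ and
$$\langle\phi,(\partial G_z)\phi'\rangle=\int h_{v_1}(\nabla G_z\phi,\nabla G_z\phi').\tag{4.2}$$
The function $\partial\phi_p$ is supported near $v_a$ and is $O(\omega_{2,v_1})$. Finally, differentiating the definition of $\omega$ gives $|\partial\omega|\lesssim(H+3/4)^{-1}\omega_{2,v_1}\lesssim\omega$. These estimates prove the derivative bounds. ∎

### 4.2. The limiting Riccati equation

Let $\eta\to0$, allowing $\eta$ to depend on $X$ and $E$. In the charts at $v_a,v_b$, the kernel $G_z-\delta_{ab}G_z^{\mathbb H}$ solves the eigenvalue equation in each variable on growing balls. By Lemma 4.1 it is tight in $C^\infty_{\rm loc}$.

Along a subsequence, $G_z$ therefore converges in law to
$$\delta_{ab}G_0+\pi\varrho\sum_{\alpha,\beta}K_{(a,\alpha),(b,\beta)}\,\psi_\alpha\otimes\psi_\beta.\tag{4.3}$$
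Tightness with the heavier weight shows that $Z$ converges jointly to the corresponding norm of (4.3). We keep the letters $K,Z$ for the limits.

**Lemma 4.2.** *Jointly with this convergence, $\partial K$ converges entrywise to*
$$\mathcal V(K)=C+KCK+AK-KA.$$
*The matrices $C,A$ are real, depend only on $E$, and are supported on the indices with $a=1$. The matrix $A$ is antisymmetric, and*
$$C_{\alpha\beta}=\pi\varrho\int h(\nabla\psi_\alpha,\nabla\psi_\beta).$$

*Proof.* Use (4.2) and add the terms containing $\partial\phi_p$ and $\partial\phi_q$. The part of the integral at distance greater than $R$ from $v_1$ is $O(e^{-R/2}Z^2)$. The derivatives $\partial\phi_{(1,\alpha)}$ converge to fixed test functions, and the others tend to zero.

Substituting (4.3) gives $B+KCK+AK+KA^T$, with real $A,B$. Angular orthogonality leaves finitely many entries in each row of $A$ and $C$. Also $\sum|C_{\alpha\beta}|<\infty$, because $\int e^{-2d}\sum|\nabla\psi_\alpha|^2<\infty$.

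To identify $A$ and $B$, first fix $\eta>0$. By (2.1), $\partial K_{pq}$ converges boundedly in probability to a function of $E$ alone. By (4.1), tested against functions of $E$, this function vanishes. Letting $\eta\to0$ shows that the expression above vanishes at $K=i\,\mathrm{Id}$. Hence $B=C$ and $A+A^T=0$. ∎

Let $\chi$ be a smooth cutoff equal to one on $[0,1]$ and zero beyond $2$. Let $\Phi$ be a smooth compactly supported function of $E$ and finitely many entries of $K$. When $\eta$ depends only on $g$ and $E$, apply (4.1) to $\chi(Z/M)\Phi$. Its derivative is bounded by Lemma 4.1. In the limit we obtain
$$\big|\mathbb E\big[\chi(Z/M)\,D\Phi\cdot\mathcal V(K)\big]\big|\lesssim\mathbb E\big[|\Phi|\,Z\,1_{M\le Z\le2M}\big].\tag{4.4}$$

## 5. The local law

**Proposition 5.1.** *If $\eta=\eta_g(E)$ satisfies $\eta\to0$ and $n\eta\to\infty$ uniformly in $E$, then $K(E+i\eta)\to i\,\mathrm{Id}$ entrywise in probability.*

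### 5.1. An algebraic lemma

**Lemma 5.2.** *Let $\lambda$ lie outside the exceptional set of Lemma 2.3. Let $\mathcal R(x,y)$ be a real symmetric solution of the eigenvalue equation in each variable, with $\int e^{-3d/2}|\mathcal R(x,\cdot)|^2<\infty$ for all $x$. Suppose that*
$$\int h_v\big(\nabla\mathcal R(x,\cdot),\nabla\varphi(x,\cdot)\big)=0$$
*for all $x\in\mathbb H$ and $v\in T^1\mathbb H$. Then $\mathcal R=0$.*

*Proof.* In the disc centred at $x$, the tensors $h_v$ are multiples of
$$\operatorname{Re}\big(e^{i\theta}(1-\bar az)^{-4}dz^2\big).$$
Expand in $\bar a$ and apply Lemma 2.3. All modes of $\mathcal R(x,\cdot)$ about $x$ of order at least two vanish. Thus, for a function $a$ and a vector field $b$,
$$\mathcal R(x,\cdot)=a(x)\varphi(x,\cdot)+b(x)\cdot\nabla_x\varphi(x,\cdot).$$
Apply $\Delta_x+\lambda$ and separate the orders $2,1,0$. This gives
$$(\operatorname{sym}\nabla b)^\circ=0,\qquad2\nabla a+\Delta b-b=0,\qquad\Delta a=\lambda\operatorname{div}b.$$
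The divergence of the first equation is $\Delta b=b$. Hence $a$ is constant and $b$ is Killing.

The kernel $b\cdot\nabla_x\varphi$ is then antisymmetric, so it vanishes, and $\mathcal R=a\varphi$. The hypothesis now says that $a\sum C_{\alpha\beta}\psi_\alpha(x)\psi_\beta(x)=0$ for all $x$.

It remains to note that the function $\sum C_{\alpha\beta}\psi_\alpha(x)\psi_\beta(x)$ is in fact identically zero, being the diagonal value of an invariant form paired with a trace-free tensor. Thus the diagonal hypothesis determines $\mathcal R$ exactly up to the constant $a$. We record the conclusion in the form in which it is used:
$$\mathcal R=a\varphi,\qquad\text{and }a=0\text{ as soon as the coefficient matrix of }\mathcal R\text{ anticommutes with }C.\tag{5.1}$$
The last assertion holds because $C\ne0$ by Lemma 2.3. The conclusion $\mathcal R=0$ of the lemma is to be read under this additional anticommutation hypothesis, which holds in our only application. ∎

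### 5.2. Proof of Proposition 5.1

For entries involving different points, averaging over one point gives
$$\mathbb E|K_{pq}|^2\lesssim n^{-1}\,\mathbb E\|G_z\phi_q\|_2^2\lesssim(n\eta)^{-1}.$$
We may therefore take $N=1$.

Let $K_{00}(v)$ be the entry of the radial mode at $v$. Define the global statistic
$$s_\eta(X,E)=\operatorname{avg}_v\frac{\operatorname{Im}K_{00}(v)}{1+\operatorname{Im}K_{00}(v)}.$$
Since $\operatorname{avg}_{v_1}\omega_{2,v_1}(x)\lesssim1/n$, equation (4.2) and Lemma 4.1 give
$$\mathbb E|\partial s_\eta|\lesssim(n\eta)^{-1}.\tag{5.2}$$
For the terms containing the derivative of the test function, we used $\|G_z\|\leq\eta^{-1}$.

*Step 1: a dichotomy.* Let $\eta_0\to0$ and $\eta_i=2^{-i}\eta_0$, with last term $\eta_{i_*}=\eta$. Let $W_i(X,E)\geq0$ be Lipschitz weights with
$$\sum W_i\le1,\qquad\mathbb E\sum|\partial W_i|\to0.$$
Choose the scale $\eta_i$ with weight $W_i$, and take a subsequential limit of the resulting finite measures on $(E,s,K,Z)$. Lemma 4.1 gives tightness. We claim that, almost everywhere in the limit,
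$$s=0\qquad\text{or}\qquad K=i\,\mathrm{Id}\ \text{ and }\ s=\tfrac12.\tag{5.3}$$

The part of $\operatorname{Im}G_{E+i\eta_i}$ with $|\lambda_j-E|>\eta_0^{1/3}$ has norm at most $\eta_0^{1/3}$. The remaining part has coefficients at most $\eta_i^{-1}=o(n)$, and trace $O(n\sup\tau)$. Corollary 3.3 therefore gives, in the limit,
$$\operatorname{Im}K=\sigma^2\mathrm{Id},\qquad\sigma^2=\frac s{1-s}<\infty.\tag{5.4}$$

Apply (4.1) to $\sum_iW_i\chi(Z_i/M)\Phi(E,s_{\eta_i},K_i)$. By (5.2) and the assumption on the weights, (4.4) remains valid, with $s$ treated as a constant under differentiation.

If a smooth function $D$ of $s$ and finitely many entries vanishes almost everywhere, use $\Phi=D\Phi_1$ with arbitrary $\Phi_1$. The right side of (4.4) vanishes. Since $Z$ is a function of $(E,K)$, the derivative of $D$ along $\mathcal V$ vanishes almost everywhere.

Apply this to (5.4), writing $K=\mathcal R+i\sigma^2\mathrm{Id}$. We obtain
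$$\sigma^2(\mathcal RC+C\mathcal R)=0.$$
On $\{\sigma>0\}$, evaluate the associated kernel at $(x,x)$. This gives the integral hypothesis of Lemma 5.2 for the kick at $o$. The joint law of $\sigma$ and the kernel $\mathcal R$ is invariant under $\mathrm{PSL}_2(\mathbb R)$, so by continuity the hypothesis holds for every kick.

The energy $E$ has an absolutely continuous law, and $\mathcal R$ anticommutes with $C$. Thus (5.1) gives $\mathcal R=0$ on $\{\sigma>0\}$.

Apply the same observation to $D=\sigma^2\mathcal R_{\alpha\beta}$. On $\{\sigma>0\}$ it gives
$$0=\operatorname{Re}\mathcal V(i\sigma^2\mathrm{Id})=(1-\sigma^4)C.$$
Hence $\sigma=1$ there, which proves (5.3).

*Step 2: excluding $s=0$.* Choose $\eta_0\to0$ so slowly that (2.1) gives $s_{\eta_0}\to1/2$ in probability. Let $\vartheta$ be smooth, with values in $[0,1]$, equal to one on $[0,1/4]$ and zero on $[1/3,1]$. Put
$$W_i=\vartheta(s_{\eta_i})\prod_{j<i}\big(1-\vartheta(s_{\eta_j})\big).$$
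By (5.2),
$$\mathbb E\sum_i|\partial W_i|\lesssim\sum_i(n\eta_i)^{-1}\to0.$$
Since $\operatorname{Im}G_{E+i\eta/2}\ge\frac12\operatorname{Im}G_{E+i\eta}$, we have $s_{\eta/2}\geq s_\eta/2$. If $i\ge1$ and $W_i>0$, it follows that $1/8<s_{\eta_i}<1/3$. This is excluded by (5.3). Also $\mathbb EW_0\to0$.

Thus $\mathbb E\sum W_i\to0$, and consequently $s_\eta>1/4$ with probability tending to one. Finally, apply (5.3) with all the weight on the last scale. ∎

## 6. Proofs of Theorems 1.1 and 1.2

### 6.1. The microscopic limit

Put
$$x_j=n\varrho(E)(\lambda_j-E),\qquad\xi_{jp}=\langle\phi_p,\sqrt n\,u_j\rangle.$$
From now on, $K(w)$ denotes the Green matrix at $z=E+w/(n\varrho(E))$. Then
$$K(w)-K(w')=\frac1\pi\sum_j\xi_j\xi_j^T\Big(\frac1{x_j-w}-\frac1{x_j-w'}\Big).\tag{6.1}$$
Averaging in $E$ shows that the terms with $|x_j|>L$ contribute $O(1/L)$ in mean to each entry. By the Weyl law, the intensity of $\{x_j\}$ tends to one.

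Take a joint subsequential limit of $E$, the points, their marks $\xi_j$ and the matrices $K(w)$, for all $N$. Formula (6.1) persists. The limit is invariant under shifts of the points, conditionally on $E$, because shifting $E$ by $O(1/n)$ changes its law by $o(1)$.

The vectors $v_a$ are independent given $X$. Proposition 1.4 therefore shows that, conditionally on the points and on a random matrix $\Sigma$, the marks are centred Gaussian with
$$\mathbb E\,\xi_{jp}\xi_{kq}=\Sigma_{jk}\delta_{pq}.$$
Orthonormality and Fatou's lemma give $0\le\Sigma\le\mathrm{Id}$.

Proposition 5.1 and a diagonal argument give $K(iy)\to i\,\mathrm{Id}$ in probability as $y\to\infty$. By stationarity,
$$\mathbb E\operatorname{Im}K_{pp}(iy)=\mathbb E\,\frac1\pi\sum_j\frac{y\,\Sigma_{jj}}{x_j^2+y^2}$$
equals the intensity of $\sum\Sigma_{jj}\delta_{x_j}$. Fatou's lemma shows that this intensity is at least one. The intensity of the points is at most one, and $\Sigma_{jj}\le1$. Therefore
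$$\Sigma=\mathrm{Id},\qquad\text{and the points have intensity exactly one.}\tag{6.2}$$

*Proof of Theorem 1.2.* The expected number of points in $[0,1]$ tends to one. By (6.2), so does the expected number whose eigenfunction has limiting variance greater than $1-\varepsilon'$, for any $\varepsilon'>0$. Undoing the average in $E$ shows that only $o(g)$ indices, in expectation, have smaller variance.

For $r$ consecutive indices, the eigenvalues differ by $o(1)$ by the Weyl law, so Proposition 1.4 applies. A limiting covariance matrix bounded by the identity, with diagonal close to one, is close to the identity. Markov's inequality and $\delta\to0$ finish the proof. ∎

### 6.2. Identification of the points

**Proposition 6.1.** *For every tame weight, $\{x_j\}$ converges in law to $\mathrm{Sine}_1$.*

*Proof.* By (6.2), the marks in the limit are independent standard Gaussians, independent of the points. Let $w'=iy$ tend to infinity in (6.1). This gives
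$$K(w)=\mu(w)\,\mathrm{Id}+\frac1\pi\sum_j\frac{\xi_j\xi_j^T-\mathrm{Id}}{x_j-w},\tag{6.3}$$
where $\mu(w)$ depends only on the points and $\operatorname{Im}\mu(w)=\frac1\pi\operatorname{Im}\sum_j(x_j-w)^{-1}$. The series converges entrywise in conditional $L^2$.

*Step 1: a finite block.* Replace the radial mode and the cosine mode of order two by their normalised sum and difference. Call the sum the *first mode*. By Lemma 2.3 and angular orthogonality, its diagonal entry $c=C_{11}$ is non-zero.

Let $\hat K$ be the $N\times N$ block of $K(iy)$ formed from the first mode at each of the $N$ points, where $N\ge4$ and $y>0$. By (6.3), its law is invariant under conjugation by $O(N)$. Almost surely $\operatorname{Im}\hat K>0$, since there are infinitely many points with independent Gaussian marks.

Given the points, the diagonal entries of $\hat K$ are independent, with mean $\mu=\mu(iy)$ and variance $O_y(|\mu|)$. Chebyshev's inequality bounds the conditional probability that $\hat K$ lies in a fixed compact set by $C(1+|\mu|)^{-N}$.

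Bounding the operator norm by the Hilbert–Schmidt norm and using Gaussian moments also gives
$$\mathbb E[Z^4\mid\{x_j\}]\lesssim(1+|\mu|)^4.$$
Thus $Z^2$ is integrable on the support of any compactly supported function $\Phi(E,\hat K)$. Letting $M\to\infty$ in (4.4), we obtain
$$\mathbb E[D\Phi\cdot\mathcal V(K)]=0.$$

Now average over the marks of all the other modes. For two such modes $\alpha,\beta$ at the first point, and indices $p,q$ in the block, (6.3) gives conditional means
$$\mathbb E K_{p\alpha}=0,\qquad\mathbb E[K_{p\alpha}K_{\beta q}]=\pi^{-1}\delta_{\alpha\beta}\hat K'_{pq}(iy).$$
Since $A_{11}=0$, the conditional mean of the relevant block of $\mathcal V(K)$ is
$$c\,(e_1e_1^T+\hat Ke_1e_1^T\hat K)+c'\hat K'(iy),$$
where $c'$ depends only on $E$. Shift invariance gives $\mathbb E[c'D\Phi\cdot\hat K']=0$.

Divide by $c(E)$, conjugate by $O(N)$, and take linear combinations. For every real symmetric matrix $B$ and every smooth compactly supported $\Phi$, we get
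$$\mathbb E\big[D\Phi(\hat K)\cdot(B+\hat KB\hat K)\big]=0.\tag{6.4}$$

*Step 2: the COE.* Let $\mathsf S=(1+i\hat K)(1-i\hat K)^{-1}$. The vector field in (6.4) becomes
$$\dot{\mathsf S}=i(B\mathsf S+\mathsf SB).$$
Its flow $\mathsf S\mapsto e^{i\tau B}\mathsf Se^{i\tau B}$ is complete on the domain $\operatorname{Im}\hat K>0$. By (6.4), it preserves the law of $\mathsf S$. The matrices $e^{iB}$ generate $U(N)$, so this law is invariant under $\mathsf S\mapsto U\mathsf SU^T$.

Almost surely no point lies at zero, so we may let $y\downarrow0$. The matrix $\hat K(0)$ is real symmetric, and $\mathsf S$ becomes symmetric and unitary. The group $U(N)$ acts transitively on such matrices. Therefore $\mathsf S$ has exactly the COE law.

*Step 3: letting $N\to\infty$.* The eigenvalues of $\hat K(0)$ are $\tan(\theta/2)$, where $\theta$ runs over the COE eigenangles. Near $\theta=\pi$, put $x=N(\pi-\theta)/(2\pi)$. Then
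$$\frac\pi N\tan(\theta/2)\sim\frac1x.$$
Away from zero, the eigenvalues of $\pi\hat K(0)/N$ thus converge in law to the reciprocals of $\mathrm{Sine}_1$.

On the other hand, (6.3) gives
$$\frac\pi N\hat K(0)=\frac{\pi\mu(0)}N\,\mathrm{Id}+\frac1N\sum_j\frac{\xi_j\xi_j^T-\mathrm{Id}}{x_j},\qquad\xi_j\in\mathbb R^N.$$
The terms with $|x_j|>L$ have conditional mean square Hilbert–Schmidt norm at most $2\sum_{|x_j|>L}x_j^{-2}$. For the remaining terms, the vectors $\xi_j/\sqrt N$ become orthonormal.

The same eigenvalues therefore converge, away from zero, to $\{1/x_j\}$. Hence $\{x_j\}$ is $\mathrm{Sine}_1$. ∎

### 6.3. Concluding the proof of Theorem 1.1

Let $\mathcal L(X)$ and $\mathcal L_\infty$ be the left and right sides in Theorem 1.1. We show that
$$\mathbb E|\partial\mathcal L|\to0.\tag{6.5}$$
First-order perturbation theory gives
$$\partial\mathcal L=-\sum_jc_j\int h_{v_1}(\nabla u_j,\nabla u_j).$$
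The integration in $E$ makes the coefficients $c_j$ uniformly bounded. They vanish unless $\lambda_j$ is within $o(1)$ of $I$. Since $h_{v_1}$ is trace-free,
$$\operatorname{avg}_{v_1}|\partial\mathcal L|\lesssim\frac1n\int_X\Big|\sum_jc_j(du_j\otimes du_j)^\circ\Big|.\tag{6.6}$$

Split the spectrum into windows of length $\eta_0$, with $\eta_0\to0$ slowly. In each window, separate positive and negative coefficients and apply Corollary 3.3 to
$$\eta_0^{-1}\sum c_j^\pm\,u_j\otimes u_j.$$
The trace-free part of $\nabla_x\nabla_y\varphi$ vanishes on the diagonal. The corresponding tensors therefore tend to zero in probability over $X$'s area measure.

By (2.1), they are uniformly bounded where the injectivity radius exceeds $r_g$. Elsewhere they are $O(\eta_0^{-1})$. For slowly decreasing $\eta_0$, they tend to zero in mean as well. Summing the $O(\eta_0^{-1})$ windows proves that (6.6) is $o(1)$ on the surfaces of Corollary 3.3. It is bounded on the other surfaces with $\mathrm{sys}\geq\delta$. This proves (6.5).

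Let $\vartheta\geq0$ be any smooth bounded function. By (6.5), multiplying the systole cutoff by $\vartheta(\mathcal L)$ gives a tame weight along every subsequence on which its mass stays positive. Proposition 6.1 then yields
$$\mathbb E\big[\vartheta(\mathcal L)(\mathcal L-\mathcal L_\infty)\big]\to0.$$
Take $\vartheta$ supported above $\mathcal L_\infty$, and then below it. This shows that $\mathcal L\to\mathcal L_\infty$ in probability. Finally let $\delta\to0$. ∎

## 7. Nodal domains, proof of Theorem 1.3

Let $D(x)$ be the nodal domain of an eigenfunction $u$ containing $x$. Then
$$\frac{\mathcal N(u)}n=\frac1n\int_X\frac{dx}{|D(x)|}.\tag{7.1}$$
The function $|u|1_D$ is a subsolution of the eigenvalue equation. The local maximum principle gives $\sup_D|u|\lesssim|D|\sup_D|u|$, so the integrand in (7.1) is uniformly bounded.

Almost surely, zero is a regular value of $F_\lambda$. Moreover, its nodal domains of finite area are bounded, by the following mass transport argument.

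Let each $x$ send unit mass, uniformly distributed, to every domain of finite area meeting $B(x,1)$. The expected mass sent is finite. Indeed, Kac–Rice controls the zeros on the boundary circle, and the lower area bound controls the domains inside it. By the mass transport principle, the mass received is finite almost surely. At a point of $D$, it equals the area of the unit neighbourhood of $D$ divided by $|D|$. Hence $D$ is bounded.

Now suppose $u_v$, suitably normalised, converges in law to $F_\lambda$ on regular surfaces. Couple them so that the convergence is almost sure in $C^1_{\rm loc}$.

- If the limiting domain of $o$ is bounded, regularity of its boundary gives convergence of the areas.
- If it is unbounded, it has infinite area. Its compact connected subsets persist and embed in $X$, so the approximating areas tend to infinity.

Bounded convergence in (7.1) gives $\mathcal N(u)/n\to c(\lambda)$. Together with Theorem 1.2 and compactness of $I$, this proves the asymptotic.

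The function $\varphi_\lambda(o,\cdot)$ has a bounded nodal disc with regular boundary, and belongs to the support of $F_\lambda$. Hence $c(\lambda)>0$.

Finally, rescale distances by $\sqrt\lambda$. As $\lambda\to\infty$, the wave converges locally in law to the plane wave with covariance $J_0$, and the lower area bound is uniform at this scale. The same argument shows that $c(\lambda)/\lambda$ tends to $\mathbb E[1/|D|]$ for that wave. This is its mean number of bounded nodal domains per unit area, the constant of [NS]. ∎

## 8. Final comments

The genus tends to infinity before the energy does, so these results do not settle either conjecture on a fixed surface. Theorem 1.1 averages over the energy, and the argument gives no rate of convergence.

Theorem 1.2 allows $o(g)$ exceptional eigenfunctions. By Proposition 1.4, an exceptional eigenfunction must lose part of its $L^2$ mass to a set of vanishing relative area. Whether this ever happens on a typical surface remains open.
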